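# Fully Dynamic Minimum Cut in Polylogarithmic Time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We reduce fully dynamic minimum cut to fully dynamic spanning forest. For cuts of size at most $k$, the reduction is deterministic, preserves worst-case bounds, and has overhead $\mathrm{poly}(k,\log n)$. Hence a minimum cut of polylogarithmic size can be maintained exactly in polylogarithmic update time, either deterministic amortized or randomized worst-case. A $(1+\varepsilon)$-approximate minimum cut of any size can be maintained in $\mathrm{poly}(\log n/\varepsilon)$ worst-case time. The best previous bounds for both problems were $n^{o(1)}$. We also improve exact edge connectivity in simple graphs from $\tilde O(n^{12/13})$ to $\tilde O(n^{5/6})$ update time.

## 1. Introduction

Let $G=(V,E)$ be an undirected graph on $n$ vertices undergoing edge insertions and deletions. Write $\delta(S)$ for the set of edges with exactly one endpoint in $S$, and let $\lambda=\min_{\emptyset\ne S\subsetneq V}|\delta(S)|$.

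In the **$k$-bounded minimum cut problem** we must, after every update, either report that $\lambda>k$ or report $\lambda$ and the edges of a minimum cut. In the second case we also provide a polylogarithmic-time test for which side of the cut a vertex is on. The cases $k=0$ and $k=1$ correspond to connectivity and 2-edge connectivity.

### Previous work

For those two cases, Holm, de Lichtenberg and Thorup [HLT] gave deterministic polylogarithmic amortized bounds. Kapron, King and Mountjoy [KKM] gave the first polylogarithmic worst-case bound for connectivity. Gibb, Kapron, King and Thorn [GKKT] improved it, reduced the space to $\tilde O(n)$, and maintained 2-edge connectivity in that space with amortized bounds. Polylogarithmic worst-case bounds against an adaptive adversary are due to Meierhans and Probst Gutenberg [MP] for connectivity, and to Meierhans, Probst Gutenberg and Yeh [MPY] for 2-edge connectivity.

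To our knowledge, no polylogarithmic bound was known for any $k\ge2$, even with amortization and randomization. The best results were the following.

| Guarantee | Update time | Source |
|---|---|---|
| Value within a factor $\sqrt{2+o(1)}$ | polylogarithmic, amortized | Thorup, Karger [TK] |
| Exact for polylogarithmic $k$; $(1+o(1))$-approximate in general | $\tilde O(\sqrt n)$ | Thorup [Tho] |
| Exact for any $k$ | $\tilde O(k^{5.5}\sqrt n)$ | de Vos, Christiansen [dVC] |
| Exact for $k=(\log n)^{o(1)}$ | $n^{o(1)}$ | Jin, Sun, Thorup [JST] |
| Exact for $k\le 2^{O(\log^{3/4-c}n)}$, $c>0$; $(1+o(1))$-approximate in general | $n^{o(1)}$, amortized | El-Hayek, Henzinger, Li [EHL1, EHL2] |
| Exact for all $\lambda$ in simple graphs | $\tilde O(n^{12/13})$ | Kenneth-Mordoch, Krauthgamer [KK] |

Nanongkai [Nan] lists a polylogarithmic-time $(1+\varepsilon)$-approximation as a major open problem.

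### Results

Unless stated otherwise, graphs are loopless multigraphs on $n\ge2$ fixed vertices. They start empty and have at most $m$ edges at any time, where $2\le m\le n^{O(1)}$. We assume $1\le k\le n^{O(1)}$. The notation $\tilde O$ hides a fixed power of $\log n$. High-probability (w.h.p.) statements refer to update sequences of polynomial length.

**Theorem 1.** Suppose a spanning forest of a fully dynamic $n$-vertex graph can be maintained explicitly with update time $U$, against an adaptive adversary if the algorithm is randomized. Then $k$-bounded minimum cut can be maintained

* **(a)** with update time $\tilde O(k^7U)$, by a deterministic reduction;
* **(b)** with update time $\tilde O(k^5U)$, by a randomized reduction that is correct w.h.p. against an oblivious adversary.

These bounds are worst-case if $U$ is. Preprocessing initializes $\mathrm{poly}(k,\log n)$ empty forest structures and takes a further $nU\cdot\mathrm{poly}(k,\log n)$ time.

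We can take $U=O(\log^2n)$ deterministic amortized [HLT], $U=\tilde O(1)$ worst-case w.h.p. against an adaptive adversary [MP, MPY], or $U=n^{o(1)}$ deterministic worst-case [CGL+]. This gives the following.

**Corollary 2.** $k$-bounded minimum cut can be maintained

1. deterministically in $\tilde O(k^7)$ amortized time;
2. w.h.p. in $\tilde O(k^7)$ worst-case time against an adaptive adversary, and in $\tilde O(k^5)$ worst-case time against an oblivious one;
3. deterministically in $k^7n^{o(1)}$ worst-case time.

The next three results hold w.h.p. against an oblivious adversary.

**Theorem 3.** Let $1/n\le\varepsilon\le1$. In a fully dynamic graph with polynomially bounded positive integer weights, a $(1+\varepsilon)$-approximate minimum cut can be maintained in $\tilde O(\varepsilon^{-12})$ worst-case update time. The algorithm reports a $(1\pm\varepsilon)$-estimate of the minimum cut weight, and tells which side of the maintained cut a vertex is on in $\tilde O(1)$ time.

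**Theorem 4.** The exact edge connectivity of a fully dynamic simple graph can be maintained in $\tilde O(n^{5/6})$ worst-case update and query time, for all values of $\lambda$.

**Theorem 5.** In simple graphs, $k$-bounded minimum cut can be maintained in $\tilde O(k^5)$ worst-case update time and $\tilde O(k^6n)$ space, regardless of the number of edges.

All of these results concern the global minimum cut. They do not cover $s$–$t$ cut queries.

### What is new in the proof

Thorup [Tho] reduced the problem to finding the smallest *fundamental cut* of a dynamic spanning tree, that is, the smallest cut obtained by removing one tree edge. This step is the source of the factor $\sqrt n$ in [Tho, dVC]. Our main contribution (Section 3) solves it with $\tilde O(k^2)$ spanning-forest operations.

The idea is as follows. Consider a piece of the tree that is attached to the rest only at the two ends of a path. Suppose we know $2k+1$ graph edges that leave the piece from the middle of that path. However the rest of the tree is later rearranged, the tree paths of $k+1$ of these edges run along the same half of our path. That half then contains no fundamental cut of size at most $k$. A few such edges therefore guide a binary search. We show that the guides for a piece can be found by one binary search that uses the guides of its sub-pieces.

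Section 4 supplies the trees. It follows Thorup and de Vos–Christiansen, and we include a short proof of the version we need.

## 2. Finding edges across a cut

A *forest structure* is an instance of the algorithm assumed in Theorem 1. To handle parallel edges, we give it one edge per adjacent pair and keep the copies in a list.

We store all trees and forests in standard dynamic tree structures [ST, HK, AHLT]. These support the following in $\tilde O(1)$ worst-case time:

* links, cuts, and connectivity and distance queries;
* finding the $j$-th vertex, or a heaviest edge, of a path;
* changing a vertex weight, summing the vertex weights of a tree, and listing its vertices of positive weight (time per vertex).

An update to a forest structure thus costs $\tilde O(U)$. Two distance queries tell which side of a tree edge a vertex is on.

**Lemma 6.** Let $H$ be stored in a forest structure, and let membership in $S\subseteq V$ be testable in $\tilde O(1)$ time. Given $u\in S$ and $v\notin S$ that are connected in $H$, we can find an edge of $H$ leaving $S$ in $\tilde O(1)$ time.

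*Proof.* Binary search on the forest path from $u$ to $v$, always keeping a subpath that starts in $S$ and ends outside $S$. ∎

Let $T$ be any tree on $V$, not necessarily a subgraph of $G$. We treat *tree edges* (of $T$) and *graph edges* (of $G$) as different objects, even when they have the same endpoints. Let $G+T$ be the multigraph containing both.

**Lemma 7.** Let $G+T$ be stored in a forest structure. Let $S$ be a component of $T-g$, or the middle component of $T-g-g'$. For any $r\ge1$, we can list $\min(r,|\delta(S)|)$ graph edges of $\delta(S)$ in $\tilde O(rU)$ time.

*Proof.* Temporarily delete from $G+T$ the one or two tree edges leaving $S$. If there are two, insert an auxiliary edge joining the two outer components. Now $S$ and $V\setminus S$ each induce a connected subgraph, and the edges between them are exactly $\delta(S)$.

While the two sides are connected and fewer than $r$ edges have been listed, find an edge between them by Lemma 6, list it, and delete it. Finally reverse all the insertions and deletions. ∎

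## 3. The smallest fundamental cut of a dynamic tree

A graph edge *crosses* a tree edge $g$ if its endpoints lie in different components of $T-g$. Let $c(g)$ be the number of graph edges that cross $g$. A *swap* replaces one edge of $T$ by another so that $T$ remains a tree.

**Theorem 8.** Under insertions and deletions in $G$ and swaps in $T$, we can maintain $\min_g c(g)$ and a tree edge attaining it, or report that the minimum exceeds $k$. Each operation takes $\tilde O(k^2U)$ time. The algorithm is deterministic apart from its one forest structure, which stores $G+T$.

### 3.1 Ports and clusters

For each graph edge $uv$, attach to $T$ one new pendant edge at $u$ and one at $v$. These are the two *ports* of $uv$. Call the resulting tree $T^+$. A graph edge crosses $g$ exactly when $g$ separates its two ports. Each operation of Theorem 8 changes $T^+$ by two links or cuts.

A *boundary vertex* of a subtree of $T^+$ is a vertex of the subtree that is incident to an edge outside it. A *cluster* is a subtree with at least one edge and at most two boundary vertices. We use the top trees of Alstrup, Holm, de Lichtenberg and Thorup.

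**Top trees [AHLT].** For each tree of a dynamic forest of polynomial size, one can maintain a rooted binary tree of clusters with the following properties.

* The root is the whole tree, and the leaves are its single edges.
* Each non-leaf cluster is the union of its two children. They share exactly one vertex, which we call the *junction*.
* The height is at most a fixed bound $h=O(\log n)$.
* A link or cut takes $O(\log n)$ worst-case time and destroys and creates $O(\log n)$ clusters. Every other cluster keeps its edges, its boundary vertices and its descendants.

From now on, "cluster" means a node of the top tree of $T^+$. Let $\mathrm{ht}(X)$ be the height of $X$, with leaves at height $0$. We can test whether a port belongs to a cluster in $O(h)$ time by following parent pointers.

A *path cluster* is a cluster $X$ with two boundary vertices. Its *spine* $\pi(X)$ is the path between them. Ports are pendant, so a spine contains only tree edges.

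The boundary of a child of $X$ consists of the junction and those boundary vertices of $X$ that lie in the child. This implies two facts.

**(F1)** A path cluster is of one of three kinds:

* a single edge;
* a cluster with exactly one path child, which has the same spine;
* a cluster with two path children, whose spines meet at the junction and together form its spine. We call such a cluster *compound*.

**(F2)** A cluster that is not a path cluster has at most one path child.

When a spine is oriented from left to right, each spine edge $g$ splits $T^+-g$ into a left and a right component. Every port is then either left of $g$ or right of $g$.

### 3.2 Live edges

A graph edge is *internal* to a cluster $X$ if both of its ports are in $X$. It is *outgoing* from $X$ if exactly one is.

Let $X$ be a path cluster and let $g,g'\in\pi(X)$ be distinct. A port lies *between* $g$ and $g'$ if it is in the middle component of $T^+-g-g'$. That component meets $X$ and contains no boundary vertex of $X$, so every such port belongs to $X$.

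Call $g$ and $g'$ *twins in $X$* if every port between them belongs to an edge internal to $X$. Order tree edges by $c(\cdot)$, breaking ties by a fixed order on vertex pairs, and write $\prec$ for this order.

**Definition.** An edge $g\in\pi(X)$ is *live in $X$* if

1. at most $k$ edges internal to $X$ cross $g$, and
2. $g$ has no twin $g'$ in $X$ with $g'\prec g$.

**Lemma 9.** Let $X$ be a path cluster.

1. The set of edges live in $X$ does not change as long as $X$ exists.
2. Let $C$ be a path cluster below $X$ with $\pi(C)\subseteq\pi(X)$. If $g\in\pi(C)$ is live in $X$, then it is live in $C$.
3. If the $\prec$-smallest edge $g$ of $\pi(X)$ has $c(g)\le k$, then $g$ is live in $X$.

*Proof.* The cluster $X$ determines its internal edges, the spine edges they cross, and its pairs of twins. If $g$ and $g'$ are twins, then a graph edge that is not internal has no port between them, so it crosses both or neither. Hence $X$ also determines $c(g)-c(g')$. This proves 1.

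Edges internal to $C$ are internal to $X$, and so twins in $C$ are twins in $X$. This proves 2. Part 3 is immediate from the definition. ∎

We never compute the set of live edges. We only use the following test.

**Lemma 10 (comparison).** Given distinct $g,g'\in\pi(X)$, in $\tilde O(kU)$ time we can either name one of them that is not live in $X$, or find an edge outgoing from $X$ with a port between them.

*Proof.* Let $S$ be the middle component of $T-g-g'$. List up to $2k+1$ edges of $\delta(S)$ by Lemma 7. Each listed edge has exactly one port between $g$ and $g'$. It therefore crosses exactly one of them, and it is either internal or outgoing.

If some listed edge is outgoing, return it. Otherwise there are two cases.

* Exactly $2k+1$ edges were listed. Then $k+1$ internal edges cross the same one of $g,g'$, and that one is not live.
* Fewer were listed, so the list is all of $\delta(S)$. An outgoing edge with a port between $g$ and $g'$ would lie in $\delta(S)$, so $g$ and $g'$ are twins. Edges outside $\delta(S)$ cross both or neither, so the list determines $c(g)-c(g')$. The $\prec$-larger of the two is not live. ∎

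### 3.3 Records

For $0\le j\le h$ put
$$b_j=2k(h-j+1)+1,\qquad b=b_0=O(k\log n).$$
Thus $b_j\ge2k+1$, and $b_{j+1}=b_j-2k$.

Every compound cluster $X$ stores a *record*. This consists of a set $R_X\subseteq\pi(X)$ of at most $b+1$ edges, together with one of the following.

* **A pointer** to a child $D$ of $X$, such that every edge live in $X$ lies in $R_X\cup\pi(D)$.
* **A set $B_X$ of guides.** These are edges outgoing from $X$, with $b_{\mathrm{ht}(X)}\le|B_X|\le b$, that satisfy:

  **(G)** If $g$ is live in $X$ and $g\notin R_X$, then each guide's port in $X$ lies on the same side of $g$ as the junction of $X$.

A record does not depend on an orientation of the spine. By Lemma 9(1), it remains valid for as long as its cluster exists.

The next lemma is used both to find small cuts and to build new records.

**Lemma 11 (descent).** Let $Y$ be a path cluster with its spine oriented from left to right. Suppose all compound clusters at or below $Y$ have records. Let $I\subseteq E$ have an $\tilde O(1)$-time membership test. Call $g\in\pi(Y)$ *wanted* if it is live in $Y$ and at most $k$ edges of $I$ cross it.

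In $\tilde O(k)$ time we can find a set $R\subseteq\pi(Y)$ of size $\tilde O(k)$ and a set $B\subseteq E\setminus I$ such that one of the following holds.

* **(i)** $B=\emptyset$, and $R$ contains every wanted edge.
* **(ii)** $1\le b_{\mathrm{ht}(Y)}-2k\le|B|\le b$, and each edge of $B$ has a marked port in $Y$. All marked ports lie to the right of every wanted edge outside $R$.

*Proof.* Start with $C=Y$ and $R=B=\emptyset$. We move $C$ down the top tree through path clusters with $\pi(C)\subseteq\pi(Y)$, maintaining this invariant:

> Every wanted edge $g\notin R$ lies on $\pi(C)$ or to the left of $\pi(C)$. In the latter case, $B\ne\emptyset$ and all marked ports lie to the right of $g$.

If $C$ is a single edge, add it to $R$ and stop. If $C$ has exactly one path child, move to that child.

Otherwise $C$ is compound, with left child $C_1$ and right child $C_2$. Add $R_C$ to $R$. By Lemma 9(2), the wanted edges on $\pi(C)$ are live in $C$. So if the record of $C$ has a pointer, following it preserves the invariant.

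Suppose the record has guides. Each guide has one port outside $C$. Since $C$ meets the rest of $T^+$ only at the ends of its spine, that port lies either left of all edges of $\pi(C)$ or right of all of them. We say that the guide *exits left* or *exits right*. Apply the first case that holds.

1. *More than $k$ guides in $I$ exit left.* Suppose $g\in\pi(C_1)\setminus R_C$ were wanted. By (G), these guides have their ports in $C$ to the right of $g$. Their other ports lie to its left. So more than $k$ edges of $I$ cross $g$, a contradiction. Hence all wanted edges on $\pi(C_1)$ are in $R$. Move to $C_2$.

2. *More than $k$ guides in $I$ exit right.* By the symmetric argument, all wanted edges on $\pi(C_2)$ are in $R$. Move to $C_1$.

3. *Neither holds.* Then at most $2k$ guides lie in $I$. Replace $B$ by $B_C\setminus I$, and let the marked ports be the ports of these edges in $C$. We have
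$$b\ge|B|\ge b_{\mathrm{ht}(C)}-2k\ge b_{\mathrm{ht}(Y)}-2k\ge1.$$
A wanted edge to the left of $\pi(C)$ has all of $C$ on its right, including the new marked ports. A wanted edge in $\pi(C_1)\setminus R_C$ has the new marked ports on its right by (G). Move to $C_2$.

Each case preserves the invariant, and at termination the invariant gives (i) or (ii). There are at most $h+1$ steps. Each adds at most $b+1$ edges to $R$ and makes $O(b)$ membership and side tests. ∎

**Lemma 12 (building a record).** Suppose all compound clusters strictly below a compound cluster $X$ have records. Then a record for $X$ can be computed in $\tilde O(k^2U)$ time.

*Proof.* Orient $\pi(X)$, and let $Y$ and $Z$ be the left and right children. The junction is the right end of $\pi(Y)$. In this proof, "live" means live in $X$.

Every guide we choose will have its port in $Y$. No edge of $\pi(Z)$ separates such a port from the junction. So (G) only needs to be checked for edges of $\pi(Y)$, where it says that the guides' ports lie to the right of the edge.

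*Step 1: descend.* Apply Lemma 11 to $Y$, with $I$ the set of edges internal to $X$. By Lemma 9(2), every live edge on $\pi(Y)$ is wanted.

Each edge of $B$ has a port in $Y$ and is not internal to $X$, so it is outgoing from $X$. If $B\ne\emptyset$, then $|B|\ge b_{\mathrm{ht}(Y)}-2k\ge b_{\mathrm{ht}(X)}$.

If $B\neq\emptyset$, let $P$ be the set of edges of $\pi(Y)$ that have all marked ports on their right. If $B=\emptyset$, let $P=\emptyset$. In both cases $P$ is a prefix of $\pi(Y)$. Remove from $R$ all edges that lie in $P$, using $\tilde O(k^2)$ side tests. Now

$$\text{every live edge of }\pi(Y)\text{ is in }P\cup R,\text{ and }P\text{ lies entirely to the left of }R.\tag{1}$$

*Step 2: prune.* Sort $R$ from left to right and process it with a stack. If the stack is empty, push the current edge. Otherwise compare the current edge with the top of the stack, using Lemma 10 in $X$.

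* If the top is named as not live, pop it and repeat with the same current edge.
* If the current edge is named as not live, discard it.
* If an outgoing edge is returned, push the current edge and remember that outgoing edge.

This takes at most $2|R|$ comparisons, hence $\tilde O(k^2U)$ time.

Let $g_1,\dots,g_s$ be the final stack, from left to right. It contains every live edge of $R$. For each $i<s$ we have an edge $e_i$ outgoing from $X$ with a port between $g_i$ and $g_{i+1}$, and hence in $Y$. The $e_i$ are distinct, because each has only one port in $X$.

*Step 3: form the record.* Suppose $s\le b$, and set $R_X=\{g_1,\dots,g_s\}$. By (1), every live edge of $\pi(Y)\setminus R_X$ is in $P$. If $B=\emptyset$ there is no such edge, and we store a pointer to $Z$. Otherwise we store $B_X=B$, and (G) holds by the definition of $P$.

Suppose $s>b$, and set
$$R_X=\{g_{s-b},\dots,g_s\},\qquad B_X=\{e_{s-b},\dots,e_{s-1}\}.$$
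By (1), every live edge of $\pi(Y)\setminus R_X$ lies to the left of $g_{s-b}$. The $b$ guides have their ports in $X$ to the right of $g_{s-b}$. So (G) holds. ∎

### 3.4 Proof of Theorem 8

The *owner* of a tree edge $g$ is the lowest cluster that contains $g$ and is not a path cluster. It exists because the root has no boundary vertices. By (F1) and (F2), either the owner is the single edge $g$, or $g$ lies on the spine of the owner's unique path child.

The owner $X$ has at most one boundary vertex. So one component of $T^+-g$ contains no boundary vertex of $X$ and lies entirely inside $X$. The value $c(g)$ is the number of graph edges with exactly one port in that component. Hence $c(g)$ does not change while $X$ exists.

Every non-path cluster $X$ stores an edge of minimum $c(\cdot)$ among the tree edges it owns, with its value, provided this value is at most $k$. We compute it as follows.

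* If $X$ is a single tree edge, apply Lemma 7 to it with $r=k+1$.
* If $X$ has a path child $Y$, then $X$ owns exactly the edges of $\pi(Y)$. Apply Lemma 11 to $Y$ with $I=E$. Outcome (ii) is impossible, so $R$ contains all wanted edges. By Lemma 9(3), these include a minimizer whenever the minimum is at most $k$. Evaluate each edge of $R$ by Lemma 7 with $r=k+1$.
* In all other cases $X$ owns no tree edge.

This takes $\tilde O(k^2U)$ time. Every cluster also stores the best edge stored at or below it, so the root holds the answer.

To perform an operation, first update $T$, the forest structure for $G+T$, and the top tree of $T^+$. The information at all surviving clusters remains valid. Then process the $O(\log n)$ new clusters bottom-up, using Lemma 12 for compound clusters and the procedure above for non-path clusters. The total time is $\tilde O(k^2U)$. Initialization processes all clusters bottom-up in the same way. ∎

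## 4. A dynamic tree packing

Dynamic greedy tree packings are due to Thorup and Karger [TK] and Thorup [Tho]. The two-case form of Lemma 13, with $O(k^3\log m)$ trees, follows de Vos and Christiansen [dVC]. Our proof is the usual multiplicative-weights argument [PST, You].

Put
$$L=\lfloor 8(k+1)^2\ln m\rfloor+1,\qquad t=(k+1)L.$$
Fix a vertex $z$. For each $v\ne z$, introduce a *dummy edge* $zv$ of permanent weight $L-\frac12$. Dummy edges are not in $E$ and are never counted in cuts.

A *packing* consists of weight functions $w_1,\dots,w_{t+1}$ on $E$ and trees $T_1,\dots,T_t$ such that:

* $w_1$ takes values in $\{0,\dots,L\}$;
* $T_i$ is a minimum spanning tree of $G$ plus the dummy edges under $w_i$, with ties broken arbitrarily;
* $w_{i+1}(e)=w_i(e)+1$ if $e\in T_i$, and $w_{i+1}(e)=w_i(e)$ otherwise.

The dummy edges span $V$, so an edge of weight $L$ lies in no minimum spanning tree. Hence all $w_i$ take values in $\{0,\dots,L\}$. Between graph updates we keep $w_1=0$.

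For $1\le i\le t$ and $\theta\in\{0,\dots,L\}$, define
$$H_{i,\theta}=(V,\{e\in E:w_i(e)<\theta\}),\qquad
\mathrm{vol}_{i,\theta}(S)=\sum_{v\in S}\bigl|\{e\in E: v\in e,\ w_i(e)\ge\theta\}\bigr|.$$
Every component $S$ of $H_{i,\theta}$ satisfies
$$|\delta(S)|\le\mathrm{vol}_{i,\theta}(S).\tag{2}$$

**Lemma 13.** Suppose $w_1=0$ and $1\le\lambda\le k$. Then at least one of the following holds.

* **(A)** Some $H_{i,\theta}$ has a component $S\ne V$ with $\mathrm{vol}_{i,\theta}(S)\le\lambda$.
* **(B)** For more than $L/2$ indices $i$, the tree $T_i$ has a fundamental cut of size $\lambda$.

*Proof.* Assume (A) fails. Put
$$\eta=\frac1{2(\lambda+1)},\qquad \tau=\Bigl\lfloor\frac{(\lambda+1/2)L}{2}\Bigr\rfloor+1\le t,\qquad W_i=\sum_{e\in E}(1+\eta)^{w_i(e)}.$$

Consider an index $i$ with $\max_e w_i(e)<L$. Since $G$ is connected, $T_i$ uses no dummy edge. If $H_{i,\theta}$ has $p$ components, then $T_i$ has exactly $p-1$ edges of weight at least $\theta$. If $p\ge2$, every component has volume at least $\lambda+1$, so $G$ has at least $p(\lambda+1)/2$ such edges. Thus, for every $\theta$,
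$$|\{e\in T_i:w_i(e)\ge\theta\}|\le\frac2{\lambda+1}\,|\{e\in E:w_i(e)\ge\theta\}|.$$
On $\{0,\dots,L\}$, the function $x\mapsto(1+\eta)^x$ is a nonnegative combination of the indicators of $x\ge\theta$. Therefore
$$W_{i+1}=W_i+\eta\sum_{e\in T_i}(1+\eta)^{w_i(e)}\le\Bigl(1+\frac{2\eta}{\lambda+1}\Bigr)W_i.$$

We claim that $\max_e w_i(e)<L$ for all $i\le\tau$. This holds for $i=1$. Suppose it holds up to some $i<\tau$. We have $W_1\le m$, $\frac{\lambda+1/2}{\lambda+1}=1-\eta$ and $\ln m<\eta^2L/2$. Hence
$$\ln W_{i+1}\le\ln m+\frac{2\eta i}{\lambda+1}\le\ln m+\eta(1-\eta)L<\Bigl(\eta-\frac{\eta^2}2\Bigr)L\le L\ln(1+\eta).$$
So no edge has $w_{i+1}(e)=L$, which proves the claim.

It follows that $T_1,\dots,T_\tau$ are spanning trees of $G$. Fix a minimum cut. Each of these trees contains at least one of its $\lambda$ edges, and each edge lies in at most $L$ of the trees. So at least $2\tau-\lambda L>L/2$ of the trees contain exactly one edge of the cut. In each such tree it is a fundamental cut. ∎

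**Lemma 14.** In $\tilde O(k^5U)$ time per graph update, we can maintain a packing with $w_1=0$, together with a component of minimum volume in each $H_{i,\theta}$. Each graph update causes at most $L$ swaps in each $T_i$.

*Proof.* Initially every $T_i$ is the dummy star. Store each $H_{i,\theta}$ in a forest structure, with vertex weights $\mathrm{vol}_{i,\theta}(\{v\})$ and with a list at each vertex of the edges counted there. Keep the component volumes of each $H_{i,\theta}$ in a balanced search tree.

Changing $w_i(e)$ between $\theta-1$ and $\theta$ affects only the structure with indices $(i,\theta)$, and costs $\tilde O(U)$.

*Claim.* Suppose $w_i$ changes by $\pm1$ on one edge $e=uv$ and stays in $\{0,\dots,L\}$. Then $T_i$ can be repaired by at most one swap, found in $\tilde O(1)$ further time. The resulting $w_{i+1}$ changes on at most one edge, by $\pm1$.

Suppose the weight decreases. If $e\notin T_i$ and a heaviest edge $f$ on the tree path from $u$ to $v$ is now strictly heavier than $e$, replace $f$ by $e$. Otherwise keep $T_i$.

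Suppose the weight increases from $\theta-1$ to $\theta$. If $e\notin T_i$, keep $T_i$. If $e\in T_i$, we need a lightest edge $f$ across its fundamental cut. Every edge across this cut has weight at least $\theta-1$.

An edge of weight exactly $\theta-1$ crosses the cut if and only if $u$ and $v$ are connected in the updated $H_{i,\theta}$. Indeed, the fundamental cycle of such an edge contains $e$, and all other edges of the cycle have weight at most $\theta-1$, so they lie in $H_{i,\theta}$. Conversely, any $u$–$v$ path in $H_{i,\theta}$ crosses the cut. So there are three cases.

* If $u$ and $v$ are connected in $H_{i,\theta}$, find $f$ by Lemma 6 and replace $e$ by $f$.
* If they are not connected and $\theta=L$, replace $e$ by the dummy edge $f$ joining $z$ to the endpoint of $e$ on the other side of the cut.
* Otherwise keep $T_i$.

If no swap occurs, only $w_{i+1}(e)$ changes, by one. If a swap occurs, it cancels the change to $w_{i+1}(e)$. Then only $w_{i+1}(f)$ changes, by one, and nothing changes if $f$ is a dummy edge. This proves the claim.

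By the claim, a unit change to $w_1$ passes through all $t$ stages in $\tilde O(tU)$ time, with at most one swap per tree.

To insert $e$, first add it with $w_i(e)=L$ for all $i$. This is still a packing. Then decrease $w_1(e)$ to $0$ in $L$ unit steps. To delete $e$, increase $w_1(e)$ to $L$ in unit steps. It then lies in no tree and can be removed.

Adding or removing an edge of weight $L$ changes two vertex weights in each of the $t(L+1)$ structures. The total cost is $\tilde O(tLU)=\tilde O(k^5U)$. ∎

## 5. Proof of Theorem 1

A forest structure on $G$ handles the case $\lambda=0$, so consider a time at which $G$ is connected.

We maintain the packing of Lemma 14. For each $i$ in a fixed set $J\subseteq\{1,\dots,t\}$, we run Theorem 8 on $G$ and a copy of $T_i$. Each of these instances receives at most $L+1$ operations per graph update. The update time is therefore
$$\tilde O(k^5U+|J|\,L\,k^2U)=\tilde O\bigl((k^5+|J|k^4)U\bigr).$$

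After each update we collect two kinds of candidates:

* a minimum-volume component of each disconnected $H_{i,\theta}$, scored by its volume;
* the fundamental cut reported for each $i\in J$, if any, scored by its size.

If some score is at most $k$, we output a candidate of smallest score. Otherwise we report $\lambda>k$.

By (2), each score is at least the size of the corresponding cut, and hence at least $\lambda$. So the output is correct when $\lambda>k$. When $\lambda\le k$, it is correct provided some candidate has score $\lambda$.

**(a)** Take $J=\{1,\dots,t\}$. Lemma 13 guarantees such a candidate. Since $t=\tilde O(k^3)$, the update time is $\tilde O(k^7U)$.

**(b)** At initialization, let $J$ consist of $q=\Theta(k\log n)$ independent uniform indices. Against an oblivious adversary, the graph and the packing evolve independently of $J$.

Fix a time at which $1\le\lambda\le k$. In case (A) of Lemma 13, there is always a candidate of score $\lambda$. In case (B), the probability that $J$ misses all the good indices is at most
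$$\Bigl(1-\frac{L}{2t}\Bigr)^q=\Bigl(1-\frac1{2(k+1)}\Bigr)^q.$$
For a suitable constant in $q$, this is below any desired inverse polynomial. A union bound over the updates gives correctness w.h.p. The update time is $\tilde O(k^5U)$.

It remains to report the cut. Side tests are dynamic tree queries. The edges of a fundamental cut are listed by Lemma 7. If the output is a component $S$ of $H_{i,\theta}$, then $\mathrm{vol}_{i,\theta}(S)=|\delta(S)|=\lambda$. So the cut edges are exactly the edges in the lists at the positive-weight vertices of $S$. ∎

## 6. Consequences

### Proof of Theorem 3

We combine Corollary 2 with sampling, as in [Tho, EHL2].

**Karger's sampling theorem [Kar].** For every constant $d$ there is a constant $C$ with the following property. Let $0<\gamma\le1$. Keep each edge of a multigraph independently, with its own probability. If every cut has expected size at least $C\gamma^{-2}\ln n$, then with probability $1-O(n^{-d})$ every cut is within a factor $1\pm\gamma$ of its expectation.

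Let $\lambda$ now denote the minimum cut weight. Put $\gamma=\varepsilon/3$, $\mu=C\gamma^{-2}\ln n$ and $k=\lceil4\mu\rceil$.

For $j=0,1,\dots,O(\log n)$, define a multigraph $G_j$ as follows. An edge of weight $w$ contributes $\lfloor w/2^j\rfloor$ parallel copies, and one more with probability equal to the fractional part of $w/2^j$. The expected size of any cut in $G_j$ is $2^{-j}$ times its weight in $G$.

We run the $\tilde O(k^5)$ algorithm of Corollary 2 on each $G_j$, keeping at most $k+1$ copies of each edge. This cap leaves cuts of size at most $k$ unchanged, and all other cuts remain larger than $k$. One update to $G$ causes $O(k\log n)$ updates in total, and so costs $\tilde O(k^6)=\tilde O(\varepsilon^{-12})$.

We take the smallest $j$ whose instance reports a cut of size at most $k$. We output that cut, with $2^j$ times its size as the estimate.

For correctness, let $j^*$ be the smallest $j\ge0$ with $2^{-j}\lambda\le2\mu$. The graph $G_0$ represents all cuts exactly, and $2^{-j}\lambda>\mu$ for $1\le j\le j^*$. So w.h.p. all cuts of all $G_j$ with $j\le j^*$ are within a factor $1\pm\gamma$ of their expectations.

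In particular, $G_{j^*}$ has a cut of size at most $2(1+\gamma)\mu\le k$, so the chosen index is at most $j^*$. The estimate is then within a factor $1\pm\gamma$ of $\lambda$. The output cut has weight at most $\frac{1+\gamma}{1-\gamma}\lambda\le(1+\varepsilon)\lambda$. ∎

### Proof of Theorem 4

Kenneth-Mordoch and Krauthgamer [KK, §2.1] prove the following. Given a threshold $\Delta$, there is an algorithm for dynamic simple graphs that maintains $\lambda$ whenever the minimum degree is at least $\Delta$. It has $\tilde O(n/\Delta)$ worst-case update and query time, and succeeds w.h.p. against an oblivious adversary.

Run it alongside our $\tilde O(k^5)$ algorithm, with $k=\Delta=\lceil n^{1/6}\rceil$. If ours reports $\lambda>k$, then the minimum degree exceeds $\Delta$, and we use their answer. Both algorithms take $\tilde O(n^{5/6})$ time. ∎

### Proof of Theorem 5

The algorithm of [GKKT, §3] maintains a spanning forest of a simple graph in $O(n\log^2n)$ words and $O(\log^4n)$ worst-case update time, w.h.p. against an oblivious adversary. That paper chains two instances to certify 2-edge connectivity. We chain $k+1$ instances, and use Lemma 6 to keep the number of updates from growing along the chain.

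Let $G_1=G$. For $1\le j\le k+1$, we run an independent instance $A_j$ on $G_j$, keep our own spanning forest $F_j$ of $G_j$, and set $G_{j+1}=G_j-F_j$. The graphs $G_j$ are not stored. An update to $G_j$ is first given to $A_j$, and is then handled as follows.

* An inserted edge is added to $F_j$ if it joins two trees. Otherwise it is inserted into $G_{j+1}$.
* A deleted edge outside $F_j$ is deleted from $G_{j+1}$.
* A deleted edge $uv\in F_j$ is removed from $F_j$. If $u$ and $v$ are still connected in the forest of $A_j$, apply Lemma 6 to that forest to find an edge leaving the $F_j$-tree of $u$. Add this edge to $F_j$ and delete it from $G_{j+1}$.

Each $G_j$ receives at most one update per update of $G$. Its update sequence depends only on the input and on the random bits of $A_1,\dots,A_{j-1}$. Hence every $A_j$ is correct w.h.p.

Let $K=F_1\cup\dots\cup F_{k+1}$. It has fewer than $(k+1)n$ edges. During one update, every replacement edge except possibly the last moves from one forest to another. So the net change to $K$ is at most one insertion and one deletion.

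If an edge of $\delta_G(S)$ lies outside $K$, then each of the $k+1$ edge-disjoint forests connects its endpoints, and so contains an edge of $\delta_G(S)$. Hence $G$ and $K$ have the same cuts of size at most $k$, with the same edges. This is the certificate of Nagamochi and Ibaraki [NI].

Now apply Theorem 1(b) to $K$ with independent randomness, using the forest structure of [MP]. That structure has near-linear initialization time and polylogarithmic update time, so with standard background rebuilding it occupies near-linear space.

There are $\tilde O(k^5)$ forest structures, each on $O(kn)$ edges. There are $\tilde O(k)$ top trees, each with $O(kn)$ clusters that store $\tilde O(k)$ words apiece. The instances $A_j$ use $\tilde O(kn)$ space and $\tilde O(k)$ time per update in total. Altogether the space is $\tilde O(k^6n)$ and the update time is $\tilde O(k^5)$. ∎

## References

* **[AHLT]** S. Alstrup, J. Holm, K. de Lichtenberg, M. Thorup. Maintaining information in fully dynamic trees with top trees. *ACM Trans. Algorithms*, 2005.
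* **[CGL+]** J. Chuzhoy, Y. Gao, J. Li, D. Nanongkai, R. Peng, T. Saranurak. A deterministic algorithm for balanced cut with applications to dynamic connectivity, flows, and beyond. FOCS 2020.
* **[dVC]** T. de Vos, A. B. G. Christiansen. Tree-packing revisited: faster fully dynamic min-cut and arboricity. SODA 2025. arXiv:2405.09141.
* **[EHL1]** A. El-Hayek, M. Henzinger, J. Li. Fully dynamic approximate minimum cut in subpolynomial time per operation. SODA 2025. arXiv:2412.15069.
* **[EHL2]** A. El-Hayek, M. Henzinger, J. Li. Deterministic and exact fully-dynamic minimum cut of superpolylogarithmic size in subpolynomial time. SODA 2026. arXiv:2512.13105.
* **[GKKT]** D. Gibb, B. Kapron, V. King, N. Thorn. Dynamic graph connectivity with improved worst case update time and sublinear space. arXiv:1509.06464.
* **[HK]** M. Henzinger, V. King. Randomized fully dynamic graph algorithms with polylogarithmic time per operation. *J. ACM*, 1999.
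* **[HLT]** J. Holm, K. de Lichtenberg, M. Thorup. Poly-logarithmic deterministic fully-dynamic algorithms for connectivity, minimum spanning tree, 2-edge, and biconnectivity. *J. ACM*, 2001.
* **[JST]** W. Jin, X. Sun, M. Thorup. Fully dynamic min-cut of superconstant size in subpolynomial time. SODA 2024. arXiv:2401.09700.
* **[Kar]** D. Karger. Random sampling in cut, flow, and network design problems. *Math. Oper. Res.*, 1999.
* **[KK]** Y. Kenneth-Mordoch, R. Krauthgamer. Fully dynamic edge connectivity in $\tilde O(n^{12/13})$ time. arXiv:2607.10689.
* **[KKM]** B. Kapron, V. King, B. Mountjoy. Dynamic graph connectivity in polylogarithmic worst case time. SODA 2013.
* **[MP]** S. Meierhans, M. Probst Gutenberg. Dynamic connectivity with expected polylogarithmic worst-case update time. arXiv:2510.08297.
* **[MPY]** S. Meierhans, M. Probst Gutenberg, Y.-C. Yeh. Dynamic connectivity, minimum spanning tree, and 2-edge connectivity with polylogarithmic worst-case update time. FOCS 2026. arXiv:2610.00491.
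* **[Nan]** D. Nanongkai. ADFOCS 2018 lectures, Exercise Set 1 and Chapter 5 (Open Problems).
* **[NI]** H. Nagamochi, T. Ibaraki. A linear-time algorithm for finding a sparse $k$-connected spanning subgraph of a $k$-connected graph. *Algorithmica*, 1992.
* **[PST]** S. Plotkin, D. Shmoys, É. Tardos. Fast approximation algorithms for fractional packing and covering problems. *Math. Oper. Res.*, 1995.
* **[ST]** D. Sleator, R. Tarjan. A data structure for dynamic trees. *J. Comput. Syst. Sci.*, 1983.
* **[Tho]** M. Thorup. Fully-dynamic min-cut. STOC 2001; *Combinatorica*, 2007.
* **[TK]** M. Thorup, D. Karger. Dynamic graph algorithms with applications. SWAT 2000.
* **[You]** N. Young. Randomized rounding without solving the linear program. SODA 1995.
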